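\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\parskip=\smallskipamount
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}

\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\DeclareMathOperator{\bias}{bias}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\err}{err}

\begin{document}

\title{Bias Implies Low Rank without Regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Kaufman and Lovett proved that a biased polynomial of degree $d$ over a prime field is a function of boundedly many of its own derivatives. We give a self-contained proof of this theorem that takes little more than a page. A Cauchy--Schwarz induction, adapted from Viola's analysis of pseudorandom generators, shows that a polynomial has almost the same bias on \emph{every} coset of a random subspace of bounded dimension. If the polynomial is biased, its derivatives along that subspace then determine it at every point. The proof works in every characteristic and needs no regularity lemma. It also replaces the original Ackermann-type bound by $O_d((1+\log(1/\delta))^{d-1})$, where $\delta$ is the bias.
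\end{abstract}

\section{Introduction}\label{sec:intro}

Throughout, $\F$ is a field of prime order $q$ and $\omega=e^{2\pi i/q}$. This paper is about two ways in which a low-degree polynomial $p:\F^n\to\F$ can be atypical. Its values may be far from uniformly distributed, or it may be determined by a few polynomials of smaller degree. The next two definitions measure these properties.

\begin{dfn}[bias]
For $p:\F^n\to\F$, put $\bias(p)=\E_{x\in\F^n}[\omega^{p(x)}]$.
\end{dfn}

\begin{dfn}[rank]
We write $\rank_{d-1}(p)$ for the least $c$ such that $p$ is a function of $c$ polynomials of degree at most $d-1$.
\end{dfn}

If $p$ has degree at most $d$, the natural polynomials of smaller degree to try are its \emph{derivatives} $D_ap(X)=p(X+a)-p(X)$, for $a\in\F^n$. Green and Tao~\cite{gt} showed that large bias forces bounded rank when $d<q$. Kaufman and Lovett removed this restriction, and showed that derivatives suffice.

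\begin{thm}[Theorem 2 in \cite{kl}]\label{thm:kl}
If $p:\F^n\to\F$ has degree at most $d$ and $|\bias(p)|\ge\delta>0$, then $p$ is a function of at most $c(d,\delta)$ of its derivatives. In particular, $\rank_{d-1}(p)\le c(d,\delta)$.
\end{thm}

Both papers start from a lemma of Bogdanov and Viola~\cite{bv}, by which a few derivatives compute $p$ on most inputs. Nearly all of their work goes into the remaining inputs, which they handle by regularizing the derivatives and counting cubes in the resulting partition of $\F^n$. This leads to Ackermann-type bounds. Bhowmick and Lovett~\cite{bl} followed the same plan to treat bias $q^{-s}$ with a bound that depends only on $d$ and $s$.

A second approach goes through the partition rank of multilinear forms. There, polynomial bounds are due to Janzer~\cite{j} and Mili\'cevi\'c~\cite{m}, a quasi-linear bound to Moshkovitz and Zhu~\cite{mz}, and a linear bound to Chen and Ye~\cite{cy}. These are substantial arguments. Moreover, passing from multilinear forms back to polynomials involves a division by $d!$. So this route applies when $d<q$, and the polynomials it produces need not be derivatives of $p$.

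We show that derivatives in suitable directions make no errors in the first place, so that there is nothing to correct.

\subsection{Our Main Results}

The first result is Theorem~\ref{thm:kl} with an explicit bound.

\begin{thm}[Few derivatives compute a biased polynomial]\label{thm:main}
Let $d\ge1$ and $s\ge0$ be integers, and put $k=(2^{d+1}-2)(s+3)$. Let $p:\F^n\to\F$ have degree at most $d$ and $|\bias(p)|\ge q^{-s}$. Then there are $c<\binom{k+d-1}{d-1}$ directions $a_1,\dots,a_c\in\F^n$ and a function $F:\F^c\to\F$ such that
$$
p(x)=F\bigl(D_{a_1}p(x),\dots,D_{a_c}p(x)\bigr)\qquad\text{for all }x\in\F^n.
$$
\end{thm}

Taking $s=\lceil\log_2(1/\delta)\rceil$ gives Theorem~\ref{thm:kl} with $c(d,\delta)=O_d((1+\log(1/\delta))^{d-1})$, independently of both $n$ and $\F$.

The worst case to average case reduction of~\cite{kl} inherits a polynomial bound. We include the deduction, which is theirs.

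\begin{thm}[Approximation implies computation]\label{thm:reduction}
Let $d,r\ge1$ and $s\ge0$ be integers, and let $p,g_1,\dots,g_r:\F^n\to\F$ have degree at most $d$. Suppose that $|\bias(p-G(g_1,\dots,g_r))|\ge q^{-s}$ for some $G:\F^r\to\F$. Then $p$ is a function of $O_d(r(r+s)^{d-1})$ polynomials, each of the form $D_ap(X)$ or $g_j(X+a)$.
\end{thm}

\begin{proof}
The function $\omega^{-G}$ is a combination of the $q^r$ characters of $\F^r$, with coefficients of modulus at most $1$. Hence some $p'=p-\sum_j\alpha_jg_j$ has $|\bias(p')|\ge q^{-s-r}$. By Theorem~\ref{thm:main}, $p'$ is a function of $D_{a_1}p',\dots,D_{a_c}p'$ with $c=O_d((r+s)^{d-1})$. These derivatives, and the difference $p-p'$, are linear combinations of the $c+r(c+1)$ polynomials $D_{a_i}p(X)$, $g_j(X+a_i)$ and $g_j(X)$.
\end{proof}

\section{Significance of Results}\label{sec:significance}

\paragraph{An elementary proof.}
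The proof of Theorem~\ref{thm:main} uses the Cauchy--Schwarz inequality, the variance of a sum of pairwise independent variables, and a count of monomials. It quotes no other result. It involves no polynomial factors, regularization, cube counting or multilinear forms, and it treats $d<q$ and $d\ge q$ alike.

\paragraph{Bounds in small characteristic.}
We are not aware of an earlier bound in Theorem~\ref{thm:kl} that is polynomial in $\log(1/\delta)$ for all degrees over a fixed field such as $\F_2$. We do not claim that the exponent $d-1$ is optimal. When $d<q$ and the polynomials are not required to be derivatives, \cite{cy} yields a better bound, linear in $s$.

\paragraph{Relation to earlier arguments.}
Two ingredients are borrowed. The first is the way $p(x)$ is recovered from an average of derivatives, which is due to Bogdanov and Viola~\cite{bv}. We use the version of Bhowmick and Lovett~\cite[Section 3]{bl}, who take the directions from a random subspace, apply pairwise independence, and bound the dimension spanned by the derivatives. That argument recovers $p(x)$ for most $x$.

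The second is the induction by which Viola~\cite{v}, building on~\cite{bv,l}, proved that a sum of $d$ small-bias generators fools polynomials of degree $d$. He reduces to derivatives in two ways, according to whether the bias is small or large. We merge these cases by subtracting the mean before squaring.

The new observation is that this induction survives when a maximum over all translates is placed \emph{inside} the expectation over the random sample. This is what turns ``most $x$'' into ``all $x$''.

\subsection{Proof Overview}

Let $f=\omega^p$ and $\mu=\bias(p)$. For a subspace $H$ and a point $x$,
\begin{equation}\label{eq:decode}
\E_{h\in H}[\omega^{D_hp(x)}]=\omega^{-p(x)}\,\E_{h\in H}[f(x+h)].
\end{equation}
If the average of $f$ on $x+H$ is very close to $\mu\neq0$, then the left side reveals $p(x)$. We therefore want a small subspace on \emph{all} of whose cosets $f$ has average close to $\mu$.

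\paragraph{From most cosets to all cosets.}
We take $H=A+B$ for independent random subspaces $A$ and $B$. Let $g(x)$ be the squared error made by averaging $f$ over $x+B$. A variance computation shows that $g$ has small mean. Expanding the square shows that $g$ is a combination, with bounded total weight, of functions $\omega^{p'}$ with $\deg p'\le d-1$. By induction, the average of $g$ on every coset of $A$ is close to its mean, and so is small. By Cauchy--Schwarz, the error is then small on every coset of $A+B$.

\subsection{Organization}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:sampling} carries out the induction, and Section~\ref{sec:calc} deduces Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

Degree means total degree. An expectation over a set is taken with the uniform distribution. For $f:\F^n\to\C$ we write $\avg(f)=\E_{x\in\F^n}[f(x)]$.

A \emph{random $k$-span} is the span $H$ of $k$ independent uniform vectors $h_1,\dots,h_k\in\F^n$, which need not be linearly independent. A surjective linear map preserves the uniform distribution. Hence, for fixed $h_1,\dots,h_k$ and uniform $t\in\F^k$, the vector $\sum_it_ih_i$ is uniform in $H$. For the same reason, the sum of independent uniform elements of subspaces $A$ and $B$ is uniform in $A+B$.

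\begin{dfn}[Worst coset error]
For a subspace $H\subseteq\F^n$ and a function $f:\F^n\to\C$, put
$$
\err_H(f)=\max_{x\in\F^n}\bigl|\E_{h\in H}[f(x+h)]-\avg(f)\bigr|.
$$
\end{dfn}

By the triangle inequality, $\err_H(\sum_j\lambda_jf_j)\le\sum_j|\lambda_j|\err_H(f_j)$ for all $\lambda_j\in\C$.

\section{Sampling on all cosets}\label{sec:sampling}

The following lemma makes no assumption on the bias of $p$.

\begin{lemma}[All cosets have almost the same bias]\label{lemma:sampling}
For integers $d,m\ge0$ put $k(d,m)=(2^{d+1}-2)m$, and let $H$ be a random $k(d,m)$-span. Then every $p:\F^n\to\F$ of degree at most $d$ satisfies
$$
\E_H[\err_H(\omega^p)]\le5q^{-m}.
$$
\end{lemma}

\begin{proof}
We use induction on $d$, for all $m$ at once. If $d=0$ then $p$ is constant and the error is zero.

Let $d\ge1$. Since $k(d,m)=k(d-1,2m)+2m$, we can write $H=A+B$, where $A$ is a random $k(d-1,2m)$-span and $B$ is an independent random $2m$-span. Put $f=\omega^p$ and $\mu=\avg(f)$, and define
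$$
u(x)=\E_{b\in B}[f(x+b)]-\mu,\qquad g(x)=|u(x)|^2 .
$$
These functions depend on $B$ but not on $A$. For every $x$, Cauchy--Schwarz gives
$$
\bigl|\E_{h\in H}[f(x+h)]-\mu\bigr|^2=\bigl|\E_{a\in A}[u(x+a)]\bigr|^2\le\E_{a\in A}[g(x+a)]\le\avg(g)+\err_A(g).
$$
The right side does not depend on $x$, so
\begin{equation}\label{eq:split}
\err_H(f)^2\le\avg(g)+\err_A(g).
\end{equation}
We bound the expectation of each term.

\emph{The first term.} Let $b_1,\dots,b_{2m}$ be the random vectors spanning $B$, and let $x\in\F^n$ be uniform and independent of them. The $q^{2m}$ points $x+\sum_it_ib_i$, for $t\in\F^{2m}$, are uniform and pairwise independent. Indeed, the difference of two of them is a uniform vector determined by the $b_i$, and each point is uniform given the $b_i$. Since $u(x)$ is the average of $f-\mu$ over these points,
\begin{equation}\label{eq:first}
\E_B[\avg(g)]=\E_{B,x}[|u(x)|^2]=q^{-2m}(1-|\mu|^2)\le q^{-2m}.
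\end{equation}

\emph{The second term.} Fix $B$. For every $x$ we have $\mu=\E_{y\in\F^n}[f(x+y)]$, and therefore
$$
u(x)=\sum_{y\in\F^n}\nu(y)f(x+y),\qquad\text{where }\nu(y)=\frac{1_B(y)}{|B|}-\frac1{q^n}.
$$
The weights $\nu(y)$ are real, and $\sum_y|\nu(y)|\le2$. Multiplying $u$ by its conjugate,
$$
g(x)=\sum_{y,z\in\F^n}\nu(y)\nu(z)\,\omega^{p(x+y)-p(x+z)}.
$$
For fixed $y$ and $z$, the polynomial $p(X+y)-p(X+z)$ has degree at most $d-1$. As $A$ is independent of $B$, the triangle inequality and the induction hypothesis for $(d-1,2m)$ give
\begin{equation}\label{eq:second}
\E_A[\err_A(g)]\le\sum_{y,z}|\nu(y)|\,|\nu(z)|\cdot5q^{-2m}\le20q^{-2m}.
\end{equation}

Combining \eqref{eq:split}, \eqref{eq:first} and \eqref{eq:second}, we get
$$
\bigl(\E_H[\err_H(f)]\bigr)^2\le\E_H[\err_H(f)^2]\le21q^{-2m}\le(5q^{-m})^2.\qedhere
$$
\end{proof}

\section{From sampling to calculation: proof of Theorem~\ref{thm:main}}\label{sec:calc}

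Let $\mu=\bias(p)$, so that $|\mu|\ge q^{-s}$. By Lemma~\ref{lemma:sampling} with $m=s+3$, there are vectors $h_1,\dots,h_k$ whose span $H$ satisfies $\err_H(\omega^p)\le5q^{-s-3}$.

\paragraph{The derivatives along $H$ determine $p$.}
By~\eqref{eq:decode}, every $x\in\F^n$ satisfies
$$
\bigl|\E_{h\in H}[\omega^{D_hp(x)}]-\mu\,\omega^{-p(x)}\bigr|\le5q^{-s-3}.
$$
Suppose that $D_hp(x)=D_hp(x')$ for all $h\in H$. Then the expectation above is the same at $x$ and at $x'$, so
$$
\bigl|\omega^{-p(x)}-\omega^{-p(x')}\bigr|\le\frac{10q^{-s-3}}{|\mu|}\le\frac{10}{q^3}<\frac4q .
$$
Distinct $q$-th roots of unity are at distance at least $2\sin(\pi/q)\ge4/q$. Hence $p(x)=p(x')$, and so $p$ is a function of the derivatives $D_hp$, $h\in H$.

This already proves Theorem~\ref{thm:kl} over a fixed field, with $c=q^k$. It remains only to reduce the number of derivatives.

\paragraph{Few of these derivatives determine the rest.}
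Expand in the variables $t_1,\dots,t_k$:
$$
p(X+t_1h_1+\dots+t_kh_k)-p(X)=\sum_{1\le|\alpha|\le d}t^\alpha p_\alpha(X),\qquad\deg p_\alpha\le d-|\alpha|.
$$
Here $t^\alpha$ ranges over monomials and $|\alpha|$ is the degree of $t^\alpha$. The $p_\alpha$ with $|\alpha|=d$ are constants, and there are $\binom{k+d-1}{d-1}-1$ other indices $\alpha$. So, modulo constants, the derivatives $D_hp$ with $h\in H$ span a space of dimension $c<\binom{k+d-1}{d-1}$. Choose a basis $D_{a_1}p,\dots,D_{a_c}p$ of this space from among them. Every $D_hp$ with $h\in H$ is an affine function of these $c$ derivatives, and therefore $p$ is a function of them. \qed

\end{document}
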